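# Construction of planar Yang–Mills theory and of its Banks–Zaks trajectory with Flow Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct planar SU(N) gauge theory with $N_f=xN$ massless quarks in four-dimensional Euclidean space, at nonzero coupling. For every $x<11/2$, including pure Yang–Mills theory, we remove the ultraviolet cutoff and prove that the Slavnov–Taylor identities hold exactly. The effective action is asymptotically free and is the Borel sum of its perturbation series. For $x$ close to $11/2$ we also remove the infrared cutoff. This gives a complete renormalization group trajectory from the free theory to an interacting fixed point, together with all correlation functions of $\bar\psi\psi$ on $\mathbb R^4$. The construction extends to every order in $1/N$.

## 1 Introduction

Flow equations [Pol84] give rigorous proofs of perturbative renormalizability. In a non-abelian gauge theory the cutoffs violate the Slavnov–Taylor identities (STI), and one has to show that these can be restored [Bec96, KM09, Cos11, FHH16]. Efremov, Guida and Kopper [EGK17] did so for massless SU(2) Yang–Mills theory, with momentum bounds uniform in both cutoffs. All these theorems concern the coefficients of a formal power series. They leave open whether the cutoffs can be removed, and the STI restored, at a nonzero value of the coupling. The constructive results at finite $N$ in [Bal89, MRS93] keep an infrared cutoff.

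The planar theory [tH74] is the natural first case, because the number of planar graphs grows only exponentially [KNN77]. Renormalons still produce factorials, so the graphs must be summed with running couplings. This idea is due to 't Hooft [tH82, tH83], who applied it to asymptotically free planar theories in which all particles are massive. Rivasseau [Riv84] proved Borel summability for the massive planar scalar model, which he presented as a model for the ultraviolet problem of planar QCD; see also [GN85]. For QCD itself the absence of masses remained an obstacle [tH02]. Non-Gaussian fixed points and complete trajectories have been constructed for scalar and fermionic models with long-range propagators [Abd07, GMR21]. The fixed point predicted for gauge theories by Caswell and by Banks and Zaks [Cas74, BZ82] has been studied by perturbation theory.

We construct the massless planar gauge theory. To our knowledge the following results are new.

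i) For $0\le x<11/2$ the ultraviolet limit of the effective action exists at small nonzero coupling. It satisfies the STI exactly and is the Borel sum of its perturbation series.

ii) For $x$ close to $11/2$ the theory exists on $\mathbb R^4$ without any cutoff. Its gauge-invariant correlation functions of $\bar\psi\psi$ are asymptotically free at short distances and scale with an anomalous dimension at long distances.

iii) The corrections of every order in $1/N^2$ exist, in a range of couplings that does not depend on the order.

The main new step is the restoration of the STI without induction on the loop order. After each step of the flow we reset the local couplings that break gauge invariance, so as to solve finitely many of the STI. The modified flow has no unstable direction, and we prove that it at least halves the entire violation of the STI. On an orbit coming from infinitely high scales the violation therefore vanishes, and then the resets do nothing. The use of a consistency condition to control the local part of the violation comes from [Bec96, EGK17].

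We do not construct the theory at finite $N$, and we do not prove reflection positivity. For pure Yang–Mills theory the infrared cutoff remains. From the literature we use the local BRST cohomology, standard facts about dimensional renormalization including the two-loop beta function, the centre manifold theorem, and the Nevanlinna–Sokal theorem. Each is stated where it is needed.

Section 2 sets up the formalism and Section 3 states the theorems. Section 4 bounds one step of the flow, and Section 5 restores the STI. Section 6 proves the theorems. The appendices treat the local cohomology and the comparison with perturbation theory.

## 2 The formalism

### 2.1 Notations

We set $x=N_f/N$, $\nu=N^{-2}$ and $\operatorname{tr}=N^{-1}\operatorname{Tr}$. We treat $x$ as a parameter, and all bounds hold for complex $|x|\le6$.

The gauge field $A_\mu$ and the ghost $c$ are traceless $N\times N$ matrices. The quark fields $\psi$ and $\bar\psi$ are $N\times N_f$ and $N_f\times N$ matrices. Each field $\phi$ has an antifield $\phi^*$, the source of its BRST variation. A scalar source $\sigma$ couples to $\bar\psi\psi$.

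| | $A$ | $c$ | $\psi,\bar\psi$ | $A^*$ | $c^*$ | $\psi^*,\bar\psi^*$ | $\sigma$ |
|---|---|---|---|---|---|---|---|
| dimension | 1 | 0 | 3/2 | 3 | 4 | 5/2 | 1 |
| ghost number | 0 | 1 | 0 | −1 | −2 | −1 | 0 |

A *letter* is a Lorentz or spinor component of one of these variables. A *type* $\tau$ is a power of $\sigma$ times a product of traces of words in the matrix letters, up to rotation and reordering. Each trace has at least two letters. We write $|\tau|$ for the number of letters and $d_\tau$ for the sum of their dimensions. At ghost number $k$ the table gives
$$|\tau|\le d_\tau+k. \tag{1}$$

A *functional* is a series
$$F=\sum_\tau\int(2\pi)^4\delta\Big(\sum_ip_i\Big)F_\tau(p)\,\tau\big(\hat\phi(p_1),\dots,\hat\phi(p_{|\tau|})\big)\prod_i\frac{d^4p_i}{(2\pi)^4}, \tag{2}$$
whose kernels have the graded symmetry of their types. By the fundamental theorems of invariant theory, the kernels are determined by the values of $F$ for large $N$ and $N_f$.

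All functionals are invariant under O(4), under charge conjugation, and under the chiral reflection $\psi\mapsto\gamma_5\psi$, $\bar\psi\mapsto-\bar\psi\gamma_5$, $\sigma\mapsto-\sigma$. Constants are dropped. Terms containing only $\sigma$ are called *vacuum terms*. They do not enter the flow of the other terms, and we record them separately.

The *dimension* of a term in the Taylor expansion of $F_\tau$ at $p=0$ is $d_\tau$ plus its degree. We denote by $\operatorname{ord}F$ the lowest dimension present in $F$, and by $\operatorname{loc}F$ the part of dimension at most 4. We call $F$ *irrelevant* if $\operatorname{loc}F=0$. The finite-dimensional space of local functionals of ghost number $k$ and dimension at most 4 is $\mathcal L^k$.

### 2.2 The classical action

With $D_\mu=\partial_\mu+gA_\mu$ and $F_{\mu\nu}=g^{-1}[D_\mu,D_\nu]$, the Batalin–Vilkovisky action is
$$S=\int d^4y\,\operatorname{tr}\Big\{-\tfrac12F_{\mu\nu}F_{\mu\nu}+\bar\psi(\gamma_\mu D_\mu+g\sigma)\psi\Big\}+\sum_\phi\langle\phi^*,s\phi\rangle .$$
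Here $sA_\mu=\partial_\mu c+g[A_\mu,c]$, $sc=-gc^2$, $s\psi=-gc\psi$, and $s\bar\psi$ is the conjugate variation. Pairings, functional derivatives and the antibracket $(\cdot,\cdot)$ refer to the form $\int\operatorname{tr}$. We have $(S,S)=0$ and $s=(S,\cdot)$. We write $S=S_0+Y$, where $S_0$ is the quadratic part, and set $Q=(S_0,\cdot)$.

The weight of a configuration is $e^{-N^2S/\hbar}$. The physical coupling is therefore
$$a=\frac{g^2\hbar}{16\pi^2}=\frac{g_{\rm YM}^2N}{16\pi^2}.$$
We keep $g$ as a fixed small constant and let $\hbar$ run.

We use the Landau gauge. The propagating components $\phi_+$ form three *sectors*: the transverse part of $A$; the pair formed by $c$ and the longitudinal part of $A^*$; and the pair $(\psi,\bar\psi)$. The components conjugate to $\phi_+$ are the spectators $\phi_-$. The free action depends only on $\phi_+$. Its inverse $G$ consists, up to constants, of
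$$\frac{\delta_{\mu\nu}p^2-p_\mu p_\nu}{(p^2)^2},\qquad\frac{p_\mu}{p^2},\qquad\frac{\gamma_\mu p_\mu}{p^2}.$$
For a triple $\omega$ of multipliers, one for each sector, $S_0[\omega]$ denotes $S_0$ with these multipliers inserted.

Complex conjugation of position-space kernels, combined with the quaternionic structure of spinors, fixes $S$ and $G$. It commutes with all operations below, so real couplings stay real.

### 2.3 Generating functionals and flow equations

As in [EGK17] we use the cutoff $\chi(p)=\exp(-(p^2)^2)$. We put $\chi_L(p)=\chi(Lp)$ for a fixed $L>1$, and $t=\ln L$.

Let $\Delta_\Gamma=\frac12N^{-2}\langle\delta/\delta\phi,\Gamma\,\delta/\delta\phi\rangle$. The integrated flow equation with propagator $\Gamma$ is
$$e^{-N^2\mathcal P_\Gamma(\hbar,V)/\hbar}=e^{\hbar\Delta_\Gamma}e^{-N^2V/\hbar}. \tag{3}$$
Thus $\mathcal P_\Gamma(\hbar,V)$ is the sum of connected graphs with vertices $V$. Graphs with $v$ labelled vertices have the factor $(-1)^{v-1}/v!$.

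An adjoint line has the colour factor $N^{-1}(\delta_{il}\delta_{jk}-N^{-1}\delta_{ij}\delta_{kl})$. Picture a vertex with $k$ traces as a sphere with $k$ holes, with its letters on the boundary circles. The first term of an adjoint line attaches a *band*, and so does a quark line. The second term deletes two letters and attaches a *tube*.

Vertices, bands, tubes and final boundary circles contribute $N^{2-k}$, $N^{-1}$, $-N^{-2}$ and $N$ respectively. A connected surface of genus $h$ thus contributes $N^{2-2h}$. Hence a graph has weight $\pm\hbar^\ell\nu^hx^e$ in $\mathcal P_\Gamma$, where $\ell$ counts its loops and $e$ its empty flavour circles.

The *planar theory* is obtained by setting $\nu=0$. An identity between connected functionals that holds for all large $N$ and $N_f$ holds at each order in $\nu$. We take $\nu=0$ until Section 6.5.

The fields must also be rescaled. For $z=(z_A,z_c,z_\psi,z_\sigma,\kappa)$ near $1$, let $Z$ multiply $A$, $c$, $(\psi,\bar\psi)$ and $\sigma$ by the respective $z_\phi$, and multiply $\phi^*$ by $\kappa/z_\phi$. Put $F^z=\kappa^{-1}F\circ Z$. Then $S_0^z=S_0[\omega]$ with
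$$\omega=(z_A^2/\kappa,\ z_c/z_A,\ z_\psi^2/\kappa).$$
In each sector define
$$m=1+(\omega^{-1}-1)(1-\chi),\qquad\tilde\chi=\chi/m,$$
and set
$$\tilde V=V^z\circ m+S_0[(\omega-1)m].$$
Here $F\circ m$ is obtained by substituting $m\phi_+$ for $\phi_+$. Since $\omega m-1=(\omega-1)\chi$, we have
$$\big(S_0[1/\chi]+V\big)^z\circ m=S_0[1/\tilde\chi]+\tilde V. \tag{4}$$
See [IIS16] for wave function renormalization of this kind.

Let $\delta_L$ be the dilation $(\delta_LF)_\tau(p)=L^{4-d_\tau}F_\tau(p/L)$. One *step* of the flow is
$$\mathcal R_z(\hbar,V)=\big(\hbar/\kappa,\ \delta_L\mathcal P_\Gamma(\hbar/\kappa,\tilde V)\big),\qquad\Gamma=(\tilde\chi-\chi_L)G. \tag{5}$$

The functions $1-\chi$ and $\tilde\chi-\chi_L$ are divisible by $(p^2)^2$. Hence, for $z$ near 1, both $\Gamma$ and the matrix by which $m$ acts on the fields are analytic on $|\operatorname{Im}p|<1$. On that domain $\Gamma$ decreases rapidly, and the matrix is $1+O(|z-1|)$.

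### 2.4 Violated Slavnov–Taylor identities

Let $(\cdot,\cdot)_\chi$ be the antibracket with $\chi$ inserted in its line. Let $\Delta^{\rm BV}_\chi=N^{-2}\sum\pm\chi\,\delta^2/\delta\phi_+\delta\phi_-$ be the corresponding Laplacian. The *violation of the STI* is
$$\mathcal D(\hbar,V)=QV+\tfrac12(V,V)_\chi-\hbar\Delta^{\rm BV}_\chi V .$$
The equation $\mathcal D=0$ is the STI of the theory with an infrared cutoff, in the form of the quantum master equation [Bec96, Cos11, IIM19].

We have
$$(Q-\hbar\Delta^{\rm BV}_\chi)e^{-N^2V/\hbar}=-N^2\hbar^{-1}\,\mathcal D\,e^{-N^2V/\hbar}.$$
The operator on the left has square zero. This gives the *consistency condition*
$$Q\mathcal D+(V,\mathcal D)_\chi-\hbar\Delta^{\rm BV}_\chi\mathcal D=0. \tag{6}$$

The violation is transported linearly by the flow:
$$\mathcal D\big(\mathcal R_z(\hbar,V)\big)=\mathcal A\,\mathcal D(\hbar,V),\qquad\mathcal AX=\delta_L\,\mathcal P'_\Gamma(\hbar/\kappa,\tilde V)\,(X^z\circ m), \tag{7}$$
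where the prime is the derivative in $\tilde V$. We check this for the three parts of the step.

*Rescaling.* With $\mathcal S=S_0[1/\chi]+V$ we have $\mathcal D=\frac12(\mathcal S,\mathcal S)_\chi-\hbar\Delta^{\rm BV}_\chi\mathcal S$. The map $F\mapsto F^z$ preserves the bracket and replaces $\hbar$ by $\hbar/\kappa$. The substitution $m$ replaces $\chi$ by $\tilde\chi$. By (4), the violation of $\tilde V$ with cutoff $\tilde\chi$ is $\mathcal D^z\circ m$.

*Integration.* Conjugation by $e^{\hbar\Delta_\Gamma}$ replaces $\phi_+$ by $\phi_++\hbar N^{-2}\Gamma\,\delta/\delta\phi_+$. Since $Q=\langle\delta S_0/\delta\phi_+,\delta/\delta\phi_-\rangle$ and $G$ inverts $S_0$,
$$e^{\hbar\Delta_\Gamma}\big(Q-\hbar\Delta^{\rm BV}_{\tilde\chi}\big)=\big(Q-\hbar\Delta^{\rm BV}_{\chi_L}\big)e^{\hbar\Delta_\Gamma}.$$
Applying this to the exponential of $\tilde V$ gives the factor $\mathcal P'_\Gamma$.

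*Dilation.* The map $\delta_L$ fixes $S_0$ and turns $\chi_L$ into $\chi$.

This proves (7) as a power series in $V$, for $V$ with finitely many types. The bounds of Section 4 extend it by continuity to all the functionals we use.

## 3 Momentum bounds

### 3.1 Weighted norms and renormalization conditions

Kernels are required to be analytic in the tube $\sum_ip_i=0$, $\sum_i|\operatorname{Im}p_i|<1$. Taking the supremum over this tube, we set
$$\|F\|_{\rho,r}=\sum_\tau\rho^{|\tau|}\sup_p|F_\tau(p)|\prod_i(1+|p_i|)^{-r}.$$
We abbreviate $\|V\|=\|V\|_{2,4}$ at ghost number 0, and $\|X\|=\|X\|_{1,6}$ at ghost number 1. The projection $\operatorname{loc}$ is bounded, by Cauchy's estimates.

**Renormalization conditions.** We call $V$ *normalized* if the coefficients of the five monomials
$$\operatorname{tr}(\partial_\mu A_\nu-\partial_\nu A_\mu)^2,\quad\operatorname{tr}A^*_\mu\partial_\mu c,\quad\operatorname{tr}\bar\psi\gamma_\mu\partial_\mu\psi,\quad\sigma\operatorname{tr}\bar\psi\psi,\quad\operatorname{tr}A^*_\mu[A_\mu,c]$$
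are the same in $S_0+\operatorname{loc}V$ as in $S$.

Let $\mathcal U\subset\mathcal L^0$ be the subspace on which these coefficients vanish. A normalized interaction has the form $V=Y+U+w$, with $U\in\mathcal U$ and $w$ irrelevant.

In $S^z$ the five coefficients are multiplied by $z_A^2/\kappa$, $z_c/z_A$, $z_\psi^2/\kappa$, $z_\sigma z_\psi^2/\kappa$ and $z_c$. These are local coordinates for $z$. Hence the tangent space $\mathcal N$ of $\{S^z\}$ at $z=1$ is a complement of $\mathcal U$.

A *trajectory* is a sequence of normalized pairs with $(\hbar_{j+1},V_{j+1})=\mathcal R_{z_j}(\hbar_j,V_j)$. The functional $V_j$ generates the connected amputated Schwinger functions with infrared cutoff $\Lambda_j=L^{-j}$, in units of $\Lambda_j$. We write $a_j=g^2\hbar_j/16\pi^2$.

Let $E_j$ be the vacuum term produced by step $j$, divided by $\hbar_{j+1}$. A physical source $\sigma$ appears at scale $j$ as
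$$\sigma_j(y)=\zeta_jL^j\sigma(L^jy),\qquad\zeta_0=1,\qquad\zeta_{j+1}=\zeta_j/z_{\sigma,j}.$$
For a trajectory defined on all of $\mathbb Z$, the logarithm of the partition function divided by $N^2$ is therefore the following power series in $\sigma$:
$$\mathcal W(\sigma)=-\sum_{j<0}\big((1-\operatorname{loc})E_j\big)(\sigma_{j+1})-\sum_{j\ge0}E_j(\sigma_{j+1}). \tag{8}$$
The subtractions are the usual contact terms $\int\sigma^2$, $\int(\partial\sigma)^2$ and $\int\sigma^4$. The derivatives $W_n$ of $\mathcal W$ at $0$ are the connected correlation functions of $\bar\psi\psi$, up to a constant normalization of this operator.

### 3.2 Theorems

We fix $L$ large and then $g$ small, and put
$$b_0=\frac{11}3-\frac{2x}3,\qquad b_1=\frac{34}3-\frac{13x}3 .$$

**Theorem 1.** *Let $0\le x<11/2$. There are $R>0$ and a function $V(a)$, analytic and bounded in norm on the disc $\operatorname{Re}(1/a)>R$, with the following properties. Each real $a_0\in(0,1/R)$ belongs to a trajectory $(\hbar_j,V_j)_{j\le0}$ with $V_j=V(a_j)$, and:*

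a) *The STI hold exactly: $\mathcal D(\hbar_j,V_j)=0$ for all $j\le0$.*

b) *As $j\to-\infty$,*
$$a_j^{-1}=2b_0\ln\Lambda_j+\frac{b_1}{b_0}\ln\ln\Lambda_j+O(1).$$

c) *For each $M$ there is a local bare interaction $V^M_{-M}\in\mathcal L^0$ at the ultraviolet cutoff $L^M$ whose trajectory has $\hbar^M_0=\hbar_0$ and satisfies*
$$\|V^M_j-V_j\|\le C(3/4)^{j+M},\qquad-M\le j\le0.$$

d) *Let $\sum_la^lV^{[l]}$ be the renormalized planar perturbation series. Throughout the disc, and for all $k$,*
$$\Big\|V(a)-\sum_{l<k}a^lV^{[l]}\Big\|\le C^{k+1}k!\,|a|^k,$$
*and $V(a)$ is the Borel sum of this series.*

At $x=0$ there are no quark loops, and the quark-free part of $V(a)$ is the effective interaction of pure planar Yang–Mills theory.

**Theorem 2.** *Let $\varepsilon=11/2-x>0$ be small enough. There is $a_*=4\varepsilon/75+O(\varepsilon^2)$ such that the following holds for every $a_0\in(0,a_*)$.*

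a) *There is a trajectory $(\hbar_j,V_j)_{j\in\mathbb Z}$ through $a_0$, bounded in norm, that satisfies the STI for all $j$. For large negative $j$ it is a trajectory of Theorem 1. As $j\to+\infty$, $a_j$ increases to $a_*$ and $V_j$ converges to a fixed point.*

b) *The series (8) converges if $|||\sigma|||:=\sup_q(1+|q|)^9|\hat\sigma(q)|$ is small. The $W_n$ are Euclidean invariant tempered distributions, and*
$$|W_n(\sigma,\dots,\sigma)|\le n!\,C^n|||\sigma|||^n.$$

c) *Let $f_1,\dots,f_n\in C_c^\infty$, $n\ge2$, have pairwise disjoint supports, and put $f^{(k)}(y)=\zeta_k^{-1}L^{-k}f(L^{-k}y)$. Then*
$$W_n(f_1^{(k)},\dots,f_n^{(k)})\longrightarrow\begin{cases}W_n^{\rm free}(f_1,\dots,f_n),&k\to-\infty,\\W_n^{*}(f_1,\dots,f_n),&k\to+\infty.\end{cases}$$
*Here $W_n^{\rm free}$ are the correlation functions for free massless quarks. There are constants $C_\pm>0$ such that $\zeta_k\sim C_-|k|^{-3/(2b_0)}$ as $k\to-\infty$ and $\zeta_k\sim C_+L^{\gamma_*k}$ as $k\to+\infty$, where*
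$$\gamma_*=\frac{4\varepsilon}{25}+O(\varepsilon^2).$$
*The $W_n^*$ are covariant under dilation by $L$, with scaling dimension $3-\gamma_*$, and $W_2^*\ne0$.*

In the sense of c), the two-point function behaves as $|y|^{-6}|\ln|y||^{-3/b_0}$ at short distances and as $|y|^{-6+2\gamma_*}$ at long distances.

**Theorem 3.** *Each trajectory of Theorem 1 or 2 extends uniquely to a trajectory of formal power series in $\nu=N^{-2}$, with $\hbar_0$ independent of $\nu$ and with each coefficient bounded uniformly in $j$. The STI hold at every order in $\nu$. In the case of Theorem 2, the series (8) converges for small $|||\sigma|||$ at every order in $\nu$.*

## 4 Bounds on the flow

The constants are chosen in the order $L$, $g$, $\eta$, where $\eta$ bounds $|\hbar|$. Constants $C$ and $O(\cdot)$ may depend on $L$ and $g$. Those in $O_L(\cdot)$ do not depend on $g$.

### 4.1 Planar graphs

We also need *pinned* functionals. These have the form (2) without the delta function and without the letter $\sigma$. Their norm is defined as before, with the supremum over all real momenta.

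**Lemma 4.** *Let*
$$\gamma=\sup_{|\operatorname{Im}p|<1}(1+|p|)^{2r}|\Gamma(p)|+\int_{\mathbb R^4}(1+|p|)^{2r}|\Gamma(p)|\,d^4p,$$
*and assume $36|\hbar|\gamma\le\rho^2$. The sum of all connected graphs of genus $h$ with labelled vertices $F_1,\dots,F_v$ has $\|\cdot\|_{\rho,r}$-norm at most*
$$C_h\,v!\,(72\gamma/\rho^2)^{v-1}\prod_i\|F_i\|_{22\rho,r}.$$
*The same holds if some of the $F_i$ are pinned.*

**Proof.** Fix the types of the vertices. Let them have $n_i$ letters, and put $n=\sum n_i$.

We first bound one graph. Choose a spanning tree, and integrate over real momenta on the other lines. The imaginary parts entering a vertex are sums over disjoint sets of external momenta, so every vertex is evaluated inside its tube. The amplitude is therefore analytic.

Each line absorbs the weights of the two letters it joins. We bound the tree lines by their supremum and the other lines by their integral. Each line then costs $\gamma$, and the external weights are reproduced. There are at most two empty circles per line, so the factors $x$ cost at most $36$ per line. Each line also lowers the weight $\rho^n$ by $\rho^2$. By hypothesis, each non-tree line costs at most $1$ in total.

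If there are pinned vertices, remove lines from the tree until each component contains exactly one of them. The removed lines carry free integration variables, and the same bound results.

We now count the graphs. By Cayley's formula, the number of spanning trees, with their end letters and a choice of band or tube for each line, is at most
$$2^{v-1}n^{v-2}\prod_in_i\le2^{v-1}\,v!\,(2e)^n .$$
The tree glues the vertices into one sphere with holes. Adding lines never lowers the genus. The genus rises if we add a tube, a band between different circles, or two crossing bands on one circle.

At genus zero the remaining lines therefore form a noncrossing partial matching on each circle. Such a matching is determined by marking each letter as opening, closing or unmatched, so there are at most $3^n$ of them.

At genus $h$, add single lines or pairs of lines that raise the genus for as long as possible. This uses at most $2h$ lines, and the rest are again noncrossing. The count is at most $(1+2n^2)^{2h}3^n\le C_h4^n$.

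Since $8e<22$, summing over the types proves the lemma. ∎

### 4.2 Irrelevant terms

**Lemma 5.** *Let $L$ be large and $1\le\rho\le2$. Take ghost number 0 and $r=4$, or ghost number 1 and $r=6$. Then $\delta_L$ is bounded from $\|\cdot\|_{\rho/44,r}$ to $\|\cdot\|_{2\rho,r}$, and*
$$\|\delta_LF\|_{2\rho,r}\le\tfrac18\|F\|_{\rho,r}\qquad\text{if }\operatorname{loc}F=0.$$
*This also holds for vacuum terms. The last inequality holds for every pinned functional of ghost number 0.*

**Proof.** By (1), $L^{4-d_\tau}\le L^{5-|\tau|}$. This gives the first claim for $L\ge88$.

If $d_\tau\ge5$, the norm of $F_\tau$ is multiplied by at most $2^{|\tau|}L^{4-d_\tau}\le C/L$.

There are finitely many other types. For these, $F_\tau$ vanishes at $0$ to order $k=5-d_\tau\le4$. Put $P=\max_i|p_i|$. Schwarz's lemma bounds $|F_\tau(p/L)|$ by the norm of $F_\tau$ times
$$C\min(1,P/L)^k\prod_i(1+|p_i|/L)^r\le C'L^{-k}\prod_i(1+|p_i|)^r .$$
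To check this inequality, treat $P\le L$ and $P\ge L$ separately and use $k\le r$. The constants do not depend on $L$, and $L^{4-d_\tau-k}=1/L$.

On a pinned kernel the dilation has the factor $L^{-d_\tau}$ in place of $L^{4-d_\tau}$, and $d_\tau\ge|\tau|\ge2$. ∎

For $z$ near 1, the substitutions $Z$ and $m$ cost at most a factor 2 in $\rho$. Lemma 4 costs a factor 22, and Lemma 5 regains both. Hence $\mathcal R_z(\hbar,V)$ and the operator $\mathcal A$ are analytic and bounded for small $\hbar$, $z-1$ and $\|V\|$.

The map $\mathcal D$ is a bounded polynomial map from $\|\cdot\|_{2,4}$ to $\|\cdot\|_{1,6}$. Indeed, $Q$ introduces at most two powers of one momentum. The number of terms is at most quadratic in the numbers of letters, and this is absorbed by lowering $\rho$.

### 4.3 Marginal and relevant terms

The operators $Q$ and $s$ preserve dimension. Since $1-\chi$ and $\tilde\chi-\chi_L$ vanish to fourth order at $p=0$, power counting gives
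$$\begin{aligned}
&\operatorname{ord}(F,F')_\chi\ge\operatorname{ord}F+\operatorname{ord}F'-4,\\
&\operatorname{ord}\big[(F,F')_\chi-(F,F')\big]\ge\operatorname{ord}F+\operatorname{ord}F',\\
&\operatorname{ord}(F\circ m-F)\ge\operatorname{ord}F+4,\\
&\operatorname{ord}(\text{tree graph with vertices }F_i\text{ and lines }\Gamma)\ge\textstyle\sum_i\operatorname{ord}F_i .
\end{aligned}\tag{9}$$
The order is at least 2 at ghost number 0, and at least 1 at ghost number 1.

**Proposition 6.** *For small $\hbar$ and $U\in\mathcal U$, and for irrelevant $w$ with $\|w\|\le2g$, there is a unique $z$ near 1 such that*
$$\mathcal R_z(\hbar,Y+U+w)=(\hbar',Y+U'+w')$$
*is normalized. The map $\Phi(\hbar,U,w)=(\hbar',U',w')$ is analytic and bounded on a larger domain, and*
$$z-1=O(|\hbar|+\|U\|^2),\qquad U'-\delta_LU=O(|\hbar|+\|U\|^2),\qquad\partial_w(z,U')=O(|\hbar|),$$
$$\|w'\|\le g,\qquad\|\partial_ww'\|\le\tfrac13 .$$

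**Proof.** At $\hbar=0$ only tree graphs contribute. By (9), a tree with several vertices has a local part only if all its vertices come from $U$. The output $V^+$ of the step therefore satisfies
$$S_0+\operatorname{loc}V^+=S^z+\delta_LU^z+O(\|U\|^2),$$
and this does not depend on $w$. Since $\delta_LU^z\in\mathcal U$, the implicit function theorem gives $z$, uniformly for $\|w\|<4g$. It also gives the first three estimates.

At $\hbar=0$ and $U=0$ we have $z=1$. Because $\|Y\|=O_L(g)$, Lemma 4 gives
$$w'=\mathcal T(w)=\delta_Lw+O_L(g^2),\qquad\mathcal T'(w)=\delta_L+O_L(g).$$
By Lemma 5 we can choose $g$ so that $\|\mathcal T(w)\|\le g/2$ and $\|\mathcal T'(w)\|\le1/4$ for $\|w\|\le2g$. The last two estimates follow for small $\hbar$ and $U$. ∎

We denote by $w_{\rm cl}$ the fixed point of the contraction $\mathcal T$.

## 5 Restoration of the STI

### 5.1 The reduced flow

The following lemma is proved in Appendix A.

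**Lemma 7.** *The kernel of $s$ on $\mathcal L^0$ is $\mathcal N$. The kernel of $s$ on $\mathcal L^1$ is $s\mathcal L^0$.*

Choose a decomposition $\mathcal L^1=s\mathcal L^0\oplus\mathcal C$ that respects dimension, and let $\pi$ be the projection on the first summand. By Lemma 7, $s:\mathcal U\to s\mathcal L^0$ is bijective and $s$ is injective on $\mathcal C$.

For irrelevant $w$, the operator $\operatorname{loc}(w,\cdot)_\chi$ strictly raises the dimension, by (9). So $s+\operatorname{loc}(w,\cdot)_\chi$ is triangular. It has a left inverse on $\mathcal C$, and its composition with $\pi$ is invertible on $\mathcal U$. Both inverses are bounded uniformly for $\|w\|<4g$.

We now solve the finite system
$$\pi\operatorname{loc}\mathcal D(\hbar,Y+U+w)=0 \tag{10}$$
for $U$. By (9) and $(S,S)=0$, it holds at $\hbar=0$, $U=0$, for every $w$. Its derivative in $U$ there is the invertible operator just described. Hence (10) has a unique small solution $U(\hbar,w)=O(|\hbar|)$, analytic in $(\hbar,w)$. Put
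$$V[\hbar,w]=Y+U(\hbar,w)+w.$$

The *reduced flow* $\Psi(\hbar,w)=(\hbar',w')$ is obtained by applying $\Phi$ to $(\hbar,U(\hbar,w),w)$ and discarding $U'$. For small $\eta$, on the domain
$$\mathbb D=\{|\hbar|\le\eta,\ \|w\|\le2g\}$$
it satisfies
$$\hbar'=\hbar+O(\hbar^2),\quad\partial_w\hbar'=O(\hbar^2),\quad\|w'\|\le g,\quad\|\partial_ww'\|\le\tfrac12,\quad\partial_\hbar w'=O(1). \tag{11}$$

### 5.2 Contraction of the violation

**Proposition 8.** *Let $\eta$ be small, and let $(\hbar,w)$ and $(\hbar',w')=\Psi(\hbar,w)$ lie in $\mathbb D$. Put $D=\mathcal D(\hbar,V[\hbar,w])$ and $D'=\mathcal D(\hbar',V[\hbar',w'])$. Then*
$$\|D'\|\le\tfrac12\|D\|,\qquad\|U'-U(\hbar',w')\|\le C|\hbar|\,\|D\| .$$

**Proof.** By (10), $\operatorname{loc}D\in\mathcal C$. Take the local part of the consistency condition (6). The terms containing $U$ or the Laplacian are $O(|\hbar|)\|D\|$. By (9), the irrelevant part of $D$ does not contribute to the other terms. Thus
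$$s\operatorname{loc}D+\operatorname{loc}(w,\operatorname{loc}D)_\chi=O(|\hbar|)\|D\| .$$
Applying the left inverse on $\mathcal C$, we obtain
$$\|\operatorname{loc}D\|\le C|\hbar|\,\|D\|. \tag{12}$$

Let $D^+=\mathcal D(\hbar',Y+U'+w')$ be the violation after the true step. By (7), $D^+=\mathcal AD$. We have $\mathcal A=\mathcal A_0+O(|\hbar|)$, where $\mathcal A_0$ is the value at $\hbar=0$, $U=0$, $z=1$.

The operator $\mathcal A_0=\delta_L+O_L(g)$ is a sum of tree graphs. By (9) it maps irrelevant functionals to irrelevant ones. By Lemma 5 its norm on them is at most $1/4$, provided $g$ was chosen small. Together with (12) this gives
$$\|D^+\|\le\big(\tfrac14+C|\hbar|\big)\|D\|,\qquad\|\operatorname{loc}D^+\|\le C|\hbar|\,\|D\| .$$

Both $U'$ and $U(\hbar',w')$ are $O(|\hbar|)$. In that region the left side of (10) is a bi-Lipschitz function of $U$. Hence
$$\|U'-U(\hbar',w')\|\le C\|\pi\operatorname{loc}D^+\|\le C|\hbar|\,\|D\| .$$
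Finally $\mathcal D$ is Lipschitz, so $\|D'-D^+\|\le C|\hbar|\,\|D\|$. ∎

**Corollary 9.** *Let $(\hbar_j,w_j)$ be an orbit of $\Psi$ in $\mathbb D$ that extends to $j=-\infty$. Then $(\hbar_j,V[\hbar_j,w_j])$ is a trajectory, and it satisfies the STI exactly.*

**Proof.** The violations $D_j$ are uniformly bounded, and $\|D_j\|\le2^{-n}\|D_{j-n}\|$ for every $n$. Hence $D_j=0$. The second inequality of Proposition 8 then shows that the discarded $U'$ equals $U(\hbar_{j+1},w_{j+1})$. ∎

**Lemma 10.** *Two orbits $(\hbar_j,w_j)_{j\le0}$ of $\Psi$ in $\mathbb D$ with the same $\hbar_0$ coincide. A bounded solution of the linearized recursion along such an orbit vanishes if its $\hbar$-component vanishes at $j=0$.*

**Proof.** Let $m_1$ and $m_2$ be the suprema of $(3/4)^{|j|}$ times the differences in $\hbar_j$ and in $w_j$, respectively. Use (11) backwards for $\hbar$ and forwards for $w$. This gives
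$$m_1\le\big(\tfrac34+C\eta\big)m_1+C\eta^2m_2,\qquad m_2\le\tfrac43\big(Cm_1+\tfrac12m_2\big).$$
Hence $m_1=m_2=0$. The linearized recursion obeys the same inequalities. ∎

## 6 Proof of Theorems 1–3

From now on we use $a$ in place of $\hbar$ as a coordinate. The map $\Psi$ has a unique formal invariant curve $w=w_{\rm cl}+\sum_{l\ge1}a^lw^{[l]}$, because $1-\mathcal T'(w_{\rm cl})$ is invertible. Appendix B proves the following.

**Lemma 11.** *On the formal invariant curve, $V[\hbar,w]$ is the renormalized planar perturbation series, and*
$$a'=a+2b_0t\,a^2+(4b_0^2t^2+2b_1t)\,a^3+O(a^4),\qquad z_\sigma=1-3ta+O(a^2). \tag{13}$$

### 6.1 The ultraviolet limit and Borel summability

We prove Theorem 1 a), b) and d) by a graph transform at a parabolic fixed point, in the spirit of [Hak98].

Put $u=1/a$ and $\alpha=2b_0t>0$. By (11) and (13), $\Psi$ takes the form
$$u'=u-\alpha+q(u,w),\qquad w'=T(u,w).$$
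Here $q=O(|u|^{-1}+\|w-w_{\rm cl}\|)$, $\partial_wq=O(1)$, and
$$\|T(u,w)-w_{\rm cl}\|\le C_1/|u|+\tfrac12\|w-w_{\rm cl}\| .$$
Take $R$ large. For $|u|>R$, the ball $\|w-w_{\rm cl}\|\le2C_1/R$ is preserved, and $|q|\le\alpha/100$ on it.

Define
$$\Omega_M=\{\operatorname{Re}u>R\}\cup\{|u|>R+2\alpha M\}.$$
We construct analytic functions $\mathsf w_M$ on $\Omega_M$ with values in this ball, starting from $\mathsf w_0=w_{\rm cl}$.

For $u'\in\Omega_{M+1}$, the open disc of radius $\alpha$ about $u'+\alpha$ lies in $\Omega_M$. By Cauchy's estimate, the map
$$u\mapsto u'+\alpha-q(u,\mathsf w_M(u))$$
is a contraction of the concentric disc of radius $\alpha/2$. Let $u$ be its fixed point, and set $\mathsf w_{M+1}(u')=T(u,\mathsf w_M(u))$.

Replacing $\mathsf w_M$ by $\mathsf w_{M-1}$ moves the fixed point by at most $C\|\mathsf w_M-\mathsf w_{M-1}\|_{\Omega_M}$. On the smaller disc, $u\mapsto T(u,\mathsf w_{M-1}(u))$ has derivative $O(1/R)$, again by Cauchy's estimate. Therefore
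$$\|\mathsf w_{M+1}-\mathsf w_M\|_{\Omega_{M+1}}\le\big(\tfrac12+O(1/R)\big)\|\mathsf w_M-\mathsf w_{M-1}\|_{\Omega_M}.$$
We take $R$ so large that this factor is at most $3/4$.

The limit $\mathsf w$ is analytic on $\operatorname{Re}u>R$. Each point of its graph has a preimage on the graph, with larger $\operatorname{Re}u$. This produces orbits extending to $j=-\infty$. Put $V(a)=V[\hbar,\mathsf w(1/a)]$. Corollary 9 proves a).

For d), consider
$$d_M(a)=V[\hbar,\mathsf w_{M+1}(1/a)]-V[\hbar,\mathsf w_M(1/a)].$$
It is analytic and bounded by $C(3/4)^M$ both on $\operatorname{Re}(1/a)>R$ and on the disc
$$|a|<r_M:=\big(R+2\alpha(M+1)\big)^{-1}.$$
The singularity at $a=0$ is removable. Treating $|a|\le r_M/2$ and $|a|>r_M/2$ separately, we see that its Taylor remainder of order $k$ is at most
$$C(3/4)^M(k+1)(2|a|/r_M)^k .$$
The sum of these bounds over $M$ is at most $C^{k+1}k!\,|a|^k$.

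So $V(a)$ has an asymptotic series with this remainder bound. By invariance it is the series of the formal invariant curve, which Lemma 11 identifies with perturbation theory. The Nevanlinna–Sokal theorem [Sok80] states that a function analytic on $\operatorname{Re}(1/a)>R$ with such remainder bounds is the Borel sum of its series. This proves d).

Finally, on the graph (13) reads
$$u'=u-2b_0t-2b_1t/u+O(u^{-2}).$$
Summing this recursion, with $\ln\Lambda_j=t|j|$, gives b).

### 6.2 Local bare interactions

We prove Theorem 1 c). Write the true step $\Phi$ as
$$\hbar=\hbar'+\varphi_1,\qquad U=\delta_L^{-1}U'+\varphi_2,\qquad w'=\varphi_3,$$
where the $\varphi_i$ are functions of $(\hbar,U,w)$. Give $\mathcal U$ a norm in which $\|\delta_L^{-1}\|\le1$. This is possible because its elements have dimension at most 4.

Measure $\hbar$, $U$ and $w$ in the units $\eta_1$, $K\eta_1$ and $g$. Choose $K$ large and then $\eta_1$ small. By Proposition 6, on the region where all three variables are at most 2 in these units, $\|\partial_w\varphi_3\|\le1/3$. All other derivatives of the $\varphi_i$ are $O(1/K+K\eta_1)$ there. Increase $R$ so that the trajectory has size at most 1 in these units.

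For $-M\le j\le0$ we impose the boundary conditions
$$w^M_{-M}=0,\qquad(\hbar^M_0,U^M_0)=(\hbar_0,U_0).$$
We regard the three equations as a fixed point problem for the deviation from the trajectory. Its norm is the supremum over $j$ of $(4/3)^{j+M}$ times the largest of its three components.

The first two equations express the value at $j$ through the value at $j+1$. They have Lipschitz constant $3/4+O(1/K+K\eta_1)$. The third has Lipschitz constant $4/9+O(1/K+K\eta_1)$. The prescribed deviation $-w_{-M}$ has size at most 1.

The problem is therefore a contraction of the unit ball. Its solution starts from the local interaction $Y+U^M_{-M}$ and satisfies c). ∎

### 6.3 The infrared fixed point

We use the centre manifold theorem [HPS77, Ioo79] in the following form. Suppose a smooth map of a Banach space has a fixed point at which the spectrum consists of the eigenvalue 1, with finite multiplicity, and a part inside the open unit disc. Then for each $k$ there is a locally invariant $C^k$ manifold tangent to the generalized eigenspace of 1. It contains all nearby fixed points.

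Apply this to $(a,x,w)\mapsto(a',x,w')$ at $(0,11/2,w_{\rm cl})$, with $k=5$. The manifold is a graph over $(a,x)$. Its Taylor expansion in $a$ agrees with the formal invariant curve. On it,
$$a'=a+a^2B(a,x),$$
with $B$ of class $C^3$, and (13) gives
$$B(0,x)=\tfrac43\varepsilon t,\qquad\partial_aB(0,\tfrac{11}2)=-25\,t .$$
Hence $B$ has a unique small zero $a_*=4\varepsilon/75+O(\varepsilon^2)$, and $B>0$ on $[0,a_*)$.

The map $a\mapsto a'$ is an increasing bijection of $[0,a_*]$, and its derivative at $a_*$ lies in $(0,1)$. Every $a_0\in(0,a_*)$ thus lies on a complete orbit. This orbit tends to 0 as $j\to-\infty$, and it converges exponentially to $a_*$ as $j\to+\infty$.

Corollary 9 applies to this orbit and to the fixed point. Lemma 10 identifies the far ultraviolet part of the orbit with that of Section 6.1. This proves Theorem 2 a).

### 6.4 Convergence of the correlation functions

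Every vertex has at least two matrix letters, so every vacuum graph has a loop. By Lemma 4, the $\|E_j\|$ are therefore bounded uniformly, also as $\hbar\to0$. For a vacuum term $F$ and small $|||\sigma|||$ we have $|F(\sigma)|\le\|F\|$.

*Ultraviolet terms.* For $j<0$,
$$F(\sigma_{j+1})=(\delta_L^{|j+1|}F)(\zeta_{j+1}\sigma),\qquad|\zeta_{j+1}|\le2^{|j+1|}.$$
On irrelevant $F$, Lemma 5 gains a factor $1/8$ at each dilation and doubles the radius $\rho$. The doubling absorbs $\zeta_{j+1}$. So the $j$-th term of (8) is $O(8^{-|j|})$.

*Infrared terms.* For $j\ge0$, put
$$X_j=V_j(\cdot,\sigma_j)-V_j(\cdot,0).$$
This is a pinned functional. Integrating over the momenta of the sources gives $\|X_0\|\le C|||\sigma|||$ for small $|||\sigma|||$.

As a power series in $\sigma$, the functional $X_{j+1}$ is the sum of the graphs of step $j$ that have at least one vertex $X_j$ and all other vertices taken at $\sigma=0$. At each fixed $j$ this is a rearrangement of sums that converge absolutely for small $\sigma$. Lemmas 4 and 5 give
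$$\|X_{j+1}\|\le\Big(\tfrac18+O_L(g)+O(|\hbar_j|+\|X_j\|)\Big)\|X_j\|\le\tfrac12\|X_j\|,$$
for $g$, $\eta$ and $|||\sigma|||$ small. The graphs without external letters give
$$|E_j(\sigma_{j+1})|\le C\|X_j\|.$$
So the $j$-th term of (8) is $O(2^{-j})$.

Thus (8) converges uniformly on a ball of complex sources. Each of its terms is Euclidean invariant. Cauchy's estimate gives Theorem 2 b).

*Scaling limits.* Let $\mathcal W^{(k)}$ be defined by (8) for the shifted trajectory $j\mapsto(\hbar_{j+k},V_{j+k})$. Then $\mathcal W(\sigma)$ and $\mathcal W^{(k)}(\sigma_k)$ differ by contact terms. These vanish on test functions with disjoint supports, so
$$W_n(f_1^{(k)},\dots,f_n^{(k)})=W^{(k)}_n(f_1,\dots,f_n).$$
Each term of $\mathcal W^{(k)}$ depends continuously on finitely many points of the orbit, and the bounds above are uniform in $k$. By dominated convergence, $\mathcal W^{(k)}$ tends to the functional of the constant orbit at $a_*$ as $k\to+\infty$. It tends to that of the constant orbit $(0,w_{\rm cl})$ as $k\to-\infty$.

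By Appendix B, $Y+w_{\rm cl}$ is the sum of tree graphs with lines $(1-\chi)G$. On the orbit $(0,w_{\rm cl})$, the term of order $n$ in $E_j$ is therefore the difference of two quark loops with $n$ insertions. Their lines are $(1-\chi(p/\Lambda))G$, with $\Lambda=\Lambda_{j+1}$ and $\Lambda=\Lambda_j$. At separated points the sum over $j$ telescopes to the free massless loop $W_n^{\rm free}$.

The same dominated convergence gives $W_2^*\to W_2^{\rm free}\ne0$ as $\varepsilon\to0$. Hence $W_2^*\neq0$ for small $\varepsilon$.

The constant orbit at $a_*$ is invariant under the shift. This gives covariance under dilation by $L$, with
$$\gamma_*=-t^{-1}\ln z_\sigma(a_*)=3a_*+O(a_*^2).$$
The behaviour of $\zeta_k$ follows from (13). For $k\to-\infty$ we use Theorem 1 b), and for $k\to+\infty$ the exponential convergence of $a_j$. This proves Theorem 2 c). ∎

### 6.5 Higher orders in 1/N

Fix $H\ge1$. Keep all graphs of genus at most $H$, and treat $\nu$ as a small complex number. By Lemma 4, the maps $\Phi$, $\mathcal D$ and $\Psi$ change by $O(\nu)$, analytically and uniformly on the same domains. They do not change at $\hbar=0$, because tree graphs have genus zero.

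Start from a planar trajectory, and choose $J$ so that $a_{-J}$ lies well inside the disc of Theorem 1. The construction of Section 6.1 tolerates a small complex change of $\alpha$. It gives orbits for $j\le-J$ that are analytic in $a_{-J}$ and $\nu$. We continue them to $j=0$.

At $\nu=0$ we have $\partial\hbar_0/\partial a_{-J}\ne0$, by Lemma 10. So we can choose $a_{-J}$ as an analytic function of $\nu$ that keeps $\hbar_0$ fixed. In the case of Theorem 2 the infrared fixed point is linearly attracting. For small $\nu$ the perturbed orbit then stays in $\mathbb D$ for all $j>0$ as well.

The orbit is analytic in $\nu$ and bounded uniformly in $j$. So its Taylor coefficients are bounded uniformly in $j$.

The identities (6) and (7) now hold up to errors $O(\nu^{H+1})$, uniformly on $\mathbb D$. The proof of Proposition 8 gives
$$\|D_{j+1}\|\le\tfrac12\|D_j\|+C|\nu|^{H+1}.$$
Hence the violations and the resets are $O(\nu^{H+1})$. Up to order $H$, the Taylor coefficients thus form a trajectory that satisfies the STI.

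The estimates of Section 6.4 hold uniformly in small $\nu$. By Cauchy's estimate they hold for each Taylor coefficient.

For uniqueness, take two such formal trajectories. Their difference at the lowest order in $\nu$ is a bounded solution of the linearized recursion for $\Phi$, with vanishing $\hbar$-component at $j=0$. If both satisfy the STI, they solve (10), so the difference solves the linearized recursion for $\Psi$. It then vanishes by Lemma 10. Uniqueness in Theorem 3 is meant within this class, and it shows that the coefficients do not depend on $H$. ∎

## Appendix A. Local cohomology

We prove Lemma 7. The bracket of two types produces no empty circle and no handle. So $s$ acts on types independently of $N$ and $N_f$. By (1), the types that occur have at most six letters. We may therefore fix $N,N_f\ge7$, and identify $\mathcal L^k$ with the local polynomials invariant under colour, flavour and the symmetries of Section 2.1.

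**Ghost number 0.** The terms of $\mathcal L^0$ that contain antifields are
$$\operatorname{tr}A^*_\mu\partial_\mu c,\qquad\operatorname{tr}A^*_\mu[A_\mu,c],\qquad\operatorname{tr}c^*c^2,\qquad\operatorname{tr}\psi^*c\psi+\text{conjugate}.$$
They describe a first-order deformation of the BRST transformations.

If $sX=0$, the deformed transformations are nilpotent to first order. Nilpotency on $A$ and on $\psi$ forces the last three coefficients to change by the same relative amount. The two remaining parameters are generated by $z_A$ and $z_c$.

After subtracting an element of $\mathcal N$, the functional $X$ is thus free of antifields and gauge invariant. It is then a combination of the integrals of $\operatorname{tr}F_{\mu\nu}F_{\mu\nu}$, $\operatorname{tr}\bar\psi\gamma_\mu D_\mu\psi$ and $\sigma\operatorname{tr}\bar\psi\psi$. These are generated by $\kappa$, $z_\psi$ and $z_\sigma$.

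Conversely, $(S^z,S^z)=0$ gives $s\mathcal N=0$.

**Ghost number 1.** We use Theorem 2 of [BH94]. For a semisimple gauge group with matter fields, it states that every $s$-closed integrated local polynomial of ghost number 1, antifields included, is $s$-exact up to the chiral anomaly.

The anomaly contains the tensor $\epsilon_{\mu\nu\rho\sigma}$ and is odd under reflections. Average over the compact symmetry group and project on dimension at most 4. It follows that the $\sigma$-independent part of a closed $X\in\mathcal L^1$ is exact, with a primitive in $\mathcal L^0$. We may therefore assume that every term of $X$ contains $\sigma$.

Dimension, O(4) and the chiral reflection leave four monomials:
$$\sigma\operatorname{tr}\bar\psi c\psi,\qquad\sigma^2\operatorname{tr}cA_\mu A_\mu,\qquad\sigma^2\operatorname{tr}A_\mu\partial_\mu c,\qquad\sigma^2\operatorname{tr}c\,\partial_\mu A_\mu .$$
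The first two are odd under charge conjugation. The third is $s(\frac12\sigma^2\operatorname{tr}A_\mu A_\mu)$. The variation of the fourth contains
$$\int\sigma^2\operatorname{tr}c\,\partial^2c=-\int\partial_\mu(\sigma^2)\operatorname{tr}c\,\partial_\mu c\ne0,$$
so its coefficient in $X$ vanishes. ∎

## Appendix B. Comparison with perturbation theory

We prove Lemma 11. Everything in this appendix is a formal series in $\hbar$. We use the following standard facts about dimensional regularization with minimal subtraction.

1. In the Landau gauge the theory is renormalized multiplicatively, by a bare action $S_b=S^{z_b}$. The regularized amplitudes obey the formal identities of Gaussian integration, and scaleless integrals vanish [BM77].

2. A change of the subtraction scale $\mu$ is equivalent to a finite rescaling of the fields, the coupling and the quark mass $m_q$. In the planar limit [Cas74, Jon74, Tar81],
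$$\mu\frac{da}{d\mu}=-2b_0a^2-2b_1a^3+O(a^4),\qquad\mu\frac{d\ln m_q}{d\mu}=-3a+O(a^2). \tag{14}$$

**The perturbative effective action.** For $\mu=1$ and a formal $z=1+O(\hbar)$, consider the four-dimensional limit of
$$\mathcal P_{(1-\chi)G}(\hbar/\kappa,\ S_b^z-S_0).$$
The cutoff does not change the counterterms, because $\chi$ decreases rapidly. The lines are smooth, so the kernels are smooth and polynomially bounded.

The violation $\mathcal D$ of this functional vanishes. This follows from the integration identity of Section 2.4, from $(S_b^z,S_b^z)=0$, and from the vanishing of the uncut Laplacian on local functionals.

Exactly one $z=\hat z(a)$ makes the functional normalized. We call the result $\hat V$, and we parametrize it by its own coupling $\hat a=a/\hat\kappa=a+O(a^2)$. This is the *renormalized planar perturbation series*. Its term of order zero is the sum of tree graphs with lines $(1-\chi)G$.

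**Invariance.** Completing the square in (3) shows the following for the effective interaction $V$ of a bare action $S_b$. Up to a constant, $\exp(-N^2(S_0[1/\chi]+V)/\hbar)$ equals
$$\int d\phi'_+\exp\Big(-\frac{N^2}\hbar\Big\{S_b(\phi'_+,\phi_-)+S_0\Big[\frac1{\chi(1-\chi)}\Big](\phi_+-\chi\phi'_+)\Big\}\Big).$$
Our definitions of $m$ and $\tilde\chi$ give
$$\frac{\omega m^2}{\chi(1-\chi)}=\frac1{\tilde\chi(1-\tilde\chi)}.$$
By (4), $\tilde V$ is therefore the effective interaction of $S_b^z$ with cutoff $\tilde\chi$. The map $\mathcal P_\Gamma$ changes this cutoff to $\chi_L$. The dilation restores $\chi$ and moves $\mu$ to $L$.

By fact 2 and the uniqueness of $\hat z$, the step $\Phi$ maps the normalized functional belonging to $a(\mu=1)$ to the one belonging to $a(\mu=1/L)$. Since $\mathcal D=0$, equation (10) holds. So $\hat V$ is a formal invariant curve of $\Psi$.

Integrating (14) from $\mu=1$ to $\mu=1/L$ gives the first formula of (13) for $a$. Its coefficients of $a^2$ and $a^3$ are unchanged by the substitution $\hat a=a+O(a^2)$. For the source, the same comparison gives
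$$z_\sigma\,\hat z_\sigma(a(1))\,\frac{m_q(1/L)}{m_q(1)}=\hat z_\sigma(a(1/L)).$$
This yields the second formula of (13).

**Uniqueness.** It remains to show that $\hat V$ is the curve of Section 6. Both curves have smooth, polynomially bounded kernels. Their terms of order zero have at least three letters; for $w_{\rm cl}$ this holds because $\mathcal T$ preserves that property. Each coefficient of the invariance equation is therefore a finite sum of graphs.

Order the kernels first by the power $l$ of $\hbar$ and then by the number of letters. We have $U(0,w)=0$, $z=1$ at $\hbar=0$, and $\hbar'=\hbar+O(\hbar^2)$. Moreover, attaching a vertex of order zero to a tree increases the number of letters. The invariance equation thus reads
$$w^{[l]}_\tau=(\delta_Lw^{[l]})_\tau+\text{terms determined by earlier kernels}.$$
The first nonzero difference $F_\tau$ between the two curves would be smooth and irrelevant, and it would satisfy
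$$F_\tau(p)=L^{n(4-d_\tau)}F_\tau(p/L^n)\qquad\text{for all }n.$$
The right side is $O(L^{-n})$ at fixed $p$. Hence $F_\tau=0$, and the two curves coincide. ∎
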